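\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\calY}{{\mathcal Y}}
\newcommand{\HH}{{\mathscr H}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\kbar}{{\overline{k}}}
\newcommand{\an}{{\mathrm{an}}}
\newcommand{\nr}{{\mathrm{nr}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defi}[1]{\textsf{#1}}

\title{Norms from points on hypersurfaces over $p$-adic function fields}
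\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a function field in $m\ge 1$ variables over a $p$-adic field and let $X\subset\PP^n_F$ be a hypersurface of degree $d$ with $d^{m+1}\le n$. Although $X$ need not have a zero-cycle of degree $1$, we prove that every element of $F^\times$ is a product of norms from the residue fields of closed points of $X$. This is the property $C^1_{m+1}$ conjectured by Kato and Kuzumaki. The bound is sharp, and nothing is assumed about $d$, $p$ or the singularities of $X$.

We also prove the corresponding statement over the maximal unramified extension of a $p$-adic field. It gives the whole conjecture of Kato and Kuzumaki for function fields of curves over such a field. The proofs use no regular models. We replace a coordinate function by a Teichm\"uller representative, show that $X$ then acquires points over all the relevant completions, and apply a local-global principle for norms on the Berkovich line.
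\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a nonempty scheme of finite type over a field $F$. For $q\ge 0$, the \defi{norm group} $N_q(X/F)$ is the subgroup of the Milnor $K$-group $K_q(F)$ generated by the norms from the residue fields of the closed points of $X$. Thus $N_0(X/F)\subset\Z$ is generated by the \defi{index} of $X$, and $N_1(X/F)$ is a subgroup of $F^\times$. For a Severi--Brauer variety, the latter is the group of reduced norms. Kato and Kuzumaki \cite{KK} call a field $F$ a \defi{$C_i^q$ field} if $N_q(X/F')=K_q(F')$ for every finite extension $F'/F$ and every hypersurface $X\subset\PP^n_{F'}$ of degree $d$ with $d^i\le n$. They conjectured that a field of characteristic $0$ is $C_i^q$ exactly when its cohomological dimension is at most $i+q$. This fails for certain fields built by transfinite induction \cite{Merkurjev, CTM}, but no counterexample is known among the fields of arithmetic geometry.

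Wittenberg \cite{Wittenberg} proved $C_1^1$ for $p$-adic fields and totally imaginary number fields. Izquierdo \cite{Izquierdo} proved the conjecture for complex function fields, and Gambardella and Kartas \cite{GK} extended this to iterated Laurent series over them. The function field of a $p$-adic curve has cohomological dimension $3$. Izquierdo and Lucchini Arteche \cite{ILA} showed that it is $C_2^2$, and they treated the case $q=2$, $d\le n$ when the curve has an unramified point (see also \cite{Gambardella}). We know of no result for $q\le 1$ over $p$-adic function fields that covers all degrees. Here we settle the case $q=1$, in every transcendence degree.

In all that follows, $K$ is a Henselian discretely valued field of characteristic $0$ whose residue field $k$ has characteristic $p>0$ and is finite or algebraically closed. We set $\delta=2$ in the first case and $\delta=1$ in the second. A finitely generated extension of $K$ of transcendence degree $m$ has cohomological dimension $m+\delta$.

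\begin{thm}\label{thm:Main}
Let $F/K$ be finitely generated of transcendence degree $m\ge1$, and let $X\subset\PP^n_F$ be the common zero locus of forms of degrees $d_1,\dots,d_r\ge 1$. If
\begin{equation}\label{eq:Main}
d_1^{\,m+\delta-1}+\dots+d_r^{\,m+\delta-1}\le n,
\end{equation}
then $N_1(X/F)=F^\times$. In particular, $F$ is a $C^1_{m+\delta-1}$ field.
\end{thm}

The bound \eqref{eq:Main} cannot be improved, and it does not force $X$ to have index $1$; see Section~\ref{sec:hypotheses}. For a single quadric over a $p$-adic function field, the theorem follows from Leep's computation of the $u$-invariant \cite{Leep}. Taking valuations of norms, we also obtain the case $q=0$ of the conjecture.

\begin{cor}\label{cor:index}
Let $F/K$ be finitely generated of transcendence degree $m\ge0$. If $X\subset\PP^n_F$ is defined by forms whose degrees satisfy $\sum_j d_j^{\,m+\delta}\le n$, then $X$ has index $1$.
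\end{cor}

For $\delta=1$ the corollary goes back to Lang \cite{Lang}. For $\delta=2$ and $m=0$ it says that $p$-adic fields are $C_2^0$, which Kato and Kuzumaki proved in prime degree and which is recorded as open in \cite{Wittenberg}.

Over a Henselian field, Creutz and Viray \cite{CV} read off the degrees of all closed points from the special fiber of a strict normal crossings model. Norm groups are studied through regular models in a similar way in \cite{Wittenberg}. In mixed characteristic such models are not known to exist in general, and alterations lose the $p$-primary information. We work with the equations of $X$ instead. Call a field \defi{$C_i'$} if any forms over it of degrees $d_1,\dots,d_r\ge 1$ in more than $\sum_j d_j^i$ variables have a nontrivial common zero. Theorem~\ref{thm:Main} is deduced from the following statement.

\begin{thm}\label{thm:universal}
Let $V$ be a scheme of finite type over $K(t)$ that has a point over every $C'_\delta$ field containing $K(t)$. Then $t\in N_1(V/K(t))$.
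\end{thm}

The proof has three parts. In Section~\ref{sec:LG} we show that a function lies in $N_1(V/K(t))$ if $V$ has local points wherever, on the Berkovich line, the function is not locally a suitable power. In Section~\ref{sec:Witt} we solve congruences in Witt vectors by a fixed point argument on a Berkovich space of approximate solutions. In Section~\ref{sec:FF} we deduce that the residue fields of the Fargues--Fontaine punctured disc, over a suitable field of constants, are $C'_\delta$. The main point there is a pigeonhole argument among the Frobenius translates of a given point. In Section~\ref{sec:proof} we approximate this disc by a polynomial cover of the $t$-line, from which $t$ is essentially a norm.

Several of these ideas have precedents. Passing to extensions from which a given element is a norm, and over which $X$ has points, is the strategy of \cite{Izquierdo} and \cite{GK}, and we follow \cite{GK} in using tame fields in place of resolution of singularities. Section~\ref{sec:LG} is in the spirit of field patching \cite{HHK, Mehmeti}. Counting equations in the digits of Witt vectors is due to Lang \cite{Lang}, and Section~\ref{sec:FF} was suggested by Fargues's conjecture that the function field of the Fargues--Fontaine curve is $C_1$. Lemma~\ref{lem:acyclic} combines the generic point argument of Bloch and Srinivas \cite{BS} with the homotopies of \cite[Chapter 6]{Ber90}. It is an analogue of the contractibility of analytifications of rationally connected varieties \cite{BF}.

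\subsection{Application to function fields of curves}
For curves, only a few pairs $(i,q)$ are in question.

\begin{cor}\label{cor:Qpnr}
Assume that $k$ is algebraically closed, for example $K=\Q_p^\nr$. The function field of a curve over $K$ is $C_i^q$ if and only if $i+q\ge2$.
\end{cor}

\begin{cor}\label{cor:Qp}
Let $F$ be the function field of a smooth projective geometrically integral curve over a $p$-adic field $K$.
\begin{enumerate}
\item The field $F$ is $C_2^1$ and $C_3^0$.
\item Assume that the curve has a point over $K^\nr$, as it does for $F=\Q_p(t)$. If $i+q\ge3$, then $N_q(X/F)=K_q(F)$ for every hypersurface $X\subset\PP^n_F$ of degree $d$ with $d^i\le n$.
\end{enumerate}
\end{cor}

The case $q=2$ of the last statement is the theorem of \cite{ILA} mentioned above. Our method does not reach the conjectured bounds for $q\ge2$.

\section{Preliminaries on $C'_i$ fields}\label{sec:prelim}

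Absolute values are nonarchimedean and, unless we say otherwise, nontrivial. For a vector $x$ we write $|x|$ for the largest absolute value of a coordinate. A subfield is \defi{existentially closed} in an extension if every scheme of finite type over the subfield with a point over the extension has a rational point. A Henselian field of characteristic $0$ is existentially closed in its completion \cite{MB}.

The first lemma is the classical count of Tsen and Lang.

\begin{lemma}\label{lem:TsenLang}
Let $F/E$ be finitely generated of transcendence degree $s$, and let $f_1,\dots,f_r$ be forms over $F$ of degrees $d_j$ in $N>\sum d_j^{i+s}$ variables. There are forms over $E$, of degrees $d'_j$ in more than $\sum (d_j')^i$ variables, any nontrivial common zero of which over an extension $E'/E$ gives a nonzero common zero of the $f_j$ in $(F\otimes_EE')^N$. In particular, if $E$ is $C_i'$, then its algebraic extensions are $C'_i$ and $E(t)$ is $C'_{i+1}$.
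\end{lemma}

\begin{proof}
Choose a finite set of generators of $F/E$ containing the coefficients of the $f_j$, and let $U_a$ be the $E$-span of the monomials of degree at most $a$ in these generators. Then $\dim U_a\sim\gamma a^s$ for some $\gamma>0$. For $x\in U_a^N$ we have $f_j(x)\in U_{d_ja+1}$, so $f_j(x)=0$ amounts to $\dim U_{d_ja+1}$ equations of degree $d_j$ in $N\dim U_a$ variables. Take $a$ large.
\end{proof}

The first part of the next lemma is a case of the main result of \cite{MB}, and the second is a variant of \cite[Theorem A]{GK}. We write $\Omega((t^{1/\infty}))=\bigcup_b\Omega((t^{1/b}))$.

\begin{lemma}\label{lem:Henselian}
Let $\Omega$ be a field of characteristic $0$ that is Henselian for an absolute value.
\begin{enumerate}
\item\label{it:approx} Let $f_1,\dots,f_r$ be forms over $\Omega$ of degrees $d_j$. If for every $\eps>0$ there is a vector $x\neq0$ over $\Omega$ with $|f_j(x)|\le\eps|x|^{d_j}$ for all $j$, then the $f_j$ have a nontrivial common zero over $\Omega$.
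\item\label{it:Puiseux} If $\Omega$ is $C_i'$, then so is $\Omega((t^{1/\infty}))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega^*$ be a nonprincipal ultrapower of $\Omega$ indexed by the positive integers. The classes of bounded sequences form a valuation ring of $\Omega^*$ containing $\Omega$. It contains the ultrapower of $\calO_\Omega$, so it is Henselian. Its value group is nontrivial and divisible. Its residue field $\Omega_1$ has characteristic $0$, hence embeds in $\Omega^*$ over $\Omega$ by Hensel's lemma. So $\Omega$ is existentially closed in $\Omega_1$.

In \eqref{it:approx}, a sequence of vectors with $|x|=1$ and $\eps\to0$ gives a nontrivial zero over $\Omega_1$, and hence one over $\Omega$. For \eqref{it:Puiseux} we use the Ax--Kochen--Ershov theorem in residue characteristic $0$ (see \cite{Kuhlmann}). The Hahn field $\Omega_1((t^\Q))$ is elementarily equivalent to $\Omega^*$, so it is $C'_i$. By the existential version of the same theorem, $\Omega((t^{1/\infty}))$ is existentially closed in $\Omega_1((t^\Q))$.
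\end{proof}

\section{A local-global principle for norms}\label{sec:LG}

In this section $K$ is complete. Let $Y$ be a smooth projective connected curve over $K$, let $Y^\an$ be its Berkovich space, and let $\calM$ be the sheaf of meromorphic functions on $Y^\an$. For an integer $\nu\ge1$ we consider the sheaf $\calQ=\calM^\times/\calM^{\times\nu}$.

\begin{lemma}\label{lem:soft}
For every closed subset $\Sigma\subset Y^\an$, the map $K(Y)^\times\to\Gamma(\Sigma,\calQ)$ is surjective.
\end{lemma}

\begin{proof}
A section over $\Sigma$ extends to a neighborhood $S$ of $\Sigma$ that is a finite union of strictly affinoid domains. We work on the analytic space $S$. By \cite{FM}, either $S=Y^\an$, or $S$ is an affinoid of the form $\{|g|\le1\}$ with $g\in K(Y)$ nonconstant.

The sheaf $\calM^\times/\calO^\times$ is a direct sum of skyscraper sheaves, and every line bundle on $S$ comes from a divisor. Hence $H^1(S,\calM^\times)=0$. Since $S$ has topological dimension at most $1$ \cite[\S3.2]{Ber90}, we also have $H^2(S,\mu_\nu)=0$, and so $H^1(S,\calM^\times/\mu_\nu)=0$. The exact sequence
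\[
1\longrightarrow\calM^\times/\mu_\nu\stackrel{\nu}{\longrightarrow}\calM^\times\longrightarrow\calQ\longrightarrow1
\]
now shows that our section is the class of some $\varphi\in\calM(S)^\times$.

If $S=Y^\an$, then $\varphi$ is rational by GAGA. Otherwise let $B$ be the ring of functions on $Y$ that are regular away from the poles of $g$. It is dense in $\calO(S)=B\otimes_{K[g]}K\langle g\rangle$. We have $\varphi\calO(S)=I\calO(S)$ for a fractional ideal $I$ of $B$, so $\varphi^{-1}I$ is dense in $\calO(S)$. Choose $\psi\in I$ with $\psi/\varphi$ so close to $1$ that it is a $\nu$th power. Then $\psi$ has the same class as $\varphi$.
\end{proof}

Now let $Y=\PP^1_K$ and $F=K(t)$. For $z\in Y^\an$ we define a completion $F_z$ of $F$ as follows. If $z$ is a closed point of the scheme $Y$, it is the fraction field of the completed local ring. Otherwise it is the completed residue field $\HH(z)$. We say that an $F$-scheme $V$ is \defi{soluble at $z$} if $V(F_z)\ne\emptyset$.

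\begin{prop}\label{prop:LG}
Let $V$ be a scheme of finite type over $F$ with a zero-cycle of degree $\nu$.
\begin{enumerate}
\item The set $U$ of points at which $V$ is soluble is open.
\item If the class of $a\in F^\times$ in $\Gamma(Y^\an,\calQ)$ has support in $U$, then $a\in N_1(V/F)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $z\in U$. Then $V$ has a point over the Henselization of $F$ in $F_z$, hence over a finite extension $K(Y')\subset F_z$ of $F$. The cover $Y'\to Y$ is \'etale at the resulting point above $z$, with trivial extension of completed residue fields. It is therefore a local isomorphism there \cite[Theorem 3.4.1]{Ber93}, and has an analytic section over a neighborhood of $z$. This proves the first statement.

Let $s$ be the class of $a$. Cover its support by finitely many open sets $U_j$, over which covers $Y_j\to Y$ with $V(K(Y_j))\ne\emptyset$ have sections. We can write $s=\prod s_j$, where $s_j$ is a global section with support in $U_j$. Indeed, for two open sets Lemma~\ref{lem:soft} provides an $s_1$ that is trivial outside $U_1$ and agrees with $s$ outside $U_2$, and the general case follows by induction.

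Transport $s_j$ to $Y_j^\an$ by the section over $U_j$, and extend it by $1$. By Lemma~\ref{lem:soft} the result is the class of some $g_j\in K(Y_j)^\times$. The germ of $N_{K(Y_j)/F}(g_j)$ at a point is the product of the local norms from the points above it, so its class is $s_j$. Thus $b=a/\prod_jN_{K(Y_j)/F}(g_j)$ is everywhere locally a $\nu$th power. Its divisor is divisible by $\nu$, so $b\in cF^{\times\nu}$ for a constant $c$. Then $c$ is a $\nu$th power in $K((t))$, hence in $K$. Finally, $F^{\times\nu}\subset N_1(V/F)$ because $V$ has a zero-cycle of degree $\nu$.
\end{proof}

\section{Congruences in Witt vectors}\label{sec:Witt}

Fix a prime $\ell$, possibly equal to $p$. If $k$ is finite, let $k'\subset\kbar$ be the union of its finite extensions of degree prime to $\ell$. If $k$ is algebraically closed, let $k'=k$.

\begin{defn}
A field $\Omega$, complete for an absolute value, is \defi{admissible} if all its finite extensions are unramified and its residue field is an algebraic extension of $k'$.
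\end{defn}

An admissible field is perfect and tame, with divisible value group. Its absolute Galois group is trivial or isomorphic to $\Z_\ell$. Its residue field is pseudo-algebraically closed, by the Lang--Weil estimates.

For a perfect ring $R$ of characteristic $p$, each element of $W(R)$ has a unique expansion $\sum[x_i]p^i$. We call $x_i$ its \defi{digit of index $i$}, and we use the same language for the truncations $W_L(R)$. The digits of a vector are the digits of its coordinates. If $f$ is a form of degree $d$ over $W(R)$, the digits of $f(x)$ are polynomials over $R$ in the $p$-power roots of the digits of $x$. They are homogeneous of degree $d$, because multiplication by $[a]$ multiplies every digit by $a$. We put $W_1(R)=R$ in any characteristic.

\begin{prop}\label{prop:Witt}
Let $\Omega$ be admissible. Let $M\ge0$ and $L_1,\dots,L_r\ge1$ be integers, and let $L=\max(M+1,L_1,\dots,L_r)$. Suppose that $\Omega$ has characteristic $p$ or that $L=1$. Let $f_1,\dots,f_r$ be forms over $W_L(\calO_\Omega)$ of degrees $d_j\ge1$ in $N$ variables, and put $n=N(M+1)-1$. Assume that one of the following holds:
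\begin{enumerate}
\item\label{it:closed} $\Omega$ is algebraically closed and $\sum L_j\le n$;
\item\label{it:general} $\sum d_jL_j<n$.
\end{enumerate}
Then for every $\eps>0$ there is an $x\in W_L(\calO_\Omega)^N$ such that some digit of $x$ of index at most $M$ is a unit and, for all $j$, the digits of $f_j(x)$ of index less than $L_j$ have absolute value at most $\eps$.
\end{prop}

We regard the homogeneous coordinates on $\PP^n$ as the digits of index at most $M$ of a vector whose other digits are zero. The conditions that $f_j(x)=0$ in $W_{L_j}$ for all $j$ amount to $\sum L_j\le n$ homogeneous equations on $\PP^n$. So they have a nonzero solution $x^*$ over a finite extension of $\Omega$. After scaling, this proves the proposition when $\Omega$ is algebraically closed. We treat case \eqref{it:general} in the next two subsections.

\subsection{The space of approximate solutions}
We may assume that $\eps\in|\Omega^\times|$. Let $\A$ be the affine space over $\Omega$ whose coordinates are the $NL$ digits of a vector in $W_L^N$. Write $\|x\|$ for the largest absolute value of a digit of $x$. Let $Z\subset\A^\an$ be the set of points $x\ne0$ such that
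\begin{enumerate}
\item[(a)] $\|x\|$ is attained by a digit of index at most $M$, and
\item[(b)] for all $j$, the digits of $f_j(x)$ of index less than $L_j$ have absolute value at most $\eps\|x\|^{d_j}$.
\end{enumerate}
Raising the inequalities to a $p$-power shows that $Z$ is semialgebraic. It is locally compact and contains the point defined by $x^*$. Our aim is to find an $\Omega$-rational point in $Z$.

\begin{lemma}\label{lem:acyclic}
If $\sum d_jL_j<n$, then the sheaf cohomology $H^*(Z,\Q)$ is that of a point.
\end{lemma}

\begin{proof}
We first show that $H^*(Z,\Q)\to H^*(Z\cap U^\an,\Q)$ is injective for every dense Zariski open $U\subset\A$. The digits of $f_j(x)$ are homogeneous and have integral coefficients. So there is an $\eta\in(0,1)$ such that (a) and (b) are preserved, over any valued extension of $\Omega$, when each digit of $x$ is changed by at most $\eta\|x\|$. For $x\in Z$ and $\lambda\in[0,1]$, let $x_\lambda$ be the image in $\A^\an$ of the Gauss point of the polydisc of radius $\lambda\eta\|x\|$ around $x$. In terms of Hasse derivatives,
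\[
|P(x_\lambda)|=\max_I|\partial_IP(x)|\,(\lambda\eta\|x\|)^{|I|}.
\]
This is a homotopy in $Z$ starting at the identity. No nonzero polynomial vanishes at $x_1$, so it ends at a map into $Z\cap U^\an$. The injectivity follows.

Next we join the generic point of $\A$ to $x^*$ by a chain of lines. Write
\[
f_j(\alpha x+\beta x')=\sum_{c=0}^{d_j}\alpha^{d_j-c}\beta^cf_{j,c}(x,x'),
\]
and set $a=\sum L_j$ and $b=\sum(d_j-1)L_j$, so that $a+b<n$. Let $E$ be an algebraic closure of $\Omega(\A)$, let $x^{(0)}\in W_L(E)^N$ be the generic vector, and let $x^{(b+1)}=x^*$. We claim that there are $x^{(1)},\dots,x^{(b)}\in\PP^n(E)$ such that, in $W_{L_j}(E)$,
\begin{equation}\label{eq:chain}
f_j(x^{(i)})=0\quad(1\le i\le b),\qquad f_{j,c}(x^{(i)},x^{(i+1)})=0\quad(0\le i\le b,\ 0<c<d_j).
\end{equation}
After raising to $p$-powers, these are equations of nonnegative multidegree on $(\PP^n)^b$. There are $a$ of the first kind for each vertex $x^{(i)}$, and $b$ of the second kind for each edge $(x^{(i)},x^{(i+1)})$. Assign each equation of the first kind to its vertex. Of the equations of the $i$th edge, assign $i$ to $x^{(i)}$ and $b-i$ to $x^{(i+1)}$. Nothing is assigned to $x^{(0)}$ or $x^{(b+1)}$, every equation has positive degree in the vertex it is assigned to, and each of $x^{(1)},\dots,x^{(b)}$ receives $a+b+1\le n$ equations. So the product of the corresponding divisor classes is nonzero in the Chow ring of $(\PP^n)^b$. The equations therefore have a common solution, as claimed.

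Choose vectors representing the $x^{(i)}$ and spread them out. We obtain a dense affine open $U\subset\A$ and a finite \'etale Galois cover $U'\to U$ such that the digits of the $x^{(i)}$ are $p$-power roots of regular functions on $U'$, and no $x^{(i)}$ vanishes at any point of $U'$. Let $Z'\subset U'^\an$ be the preimage of $Z$. Since $Z\cap U^\an$ is the quotient of $Z'$ by a finite group, pullback to $Z'$ is injective on rational cohomology. Each $x^{(i)}$ defines a continuous map $Z'\to Z$. By what we have shown, $x^{(0)}$ is injective on rational cohomology, and $x^{(b+1)}$ is constant. It remains to see that $x^{(i)}$ and $x^{(i+1)}$ are homotopic.

Above $w\in Z'$, let $(\alpha,\beta)$ be the Gauss point of the polydisc of radius $\lambda$ centered at $(1,0)$, or at $(0,1)$, in the plane over $\HH(w)$. These two paths meet at $\lambda=1$. Put $u=[\alpha]x^{(i)}$ and $u'=[\beta]x^{(i+1)}$. The vector $u+u'$ gives a homotopy from $x^{(i)}$ to $x^{(i+1)}$ in $\A^\an$, and we check that it stays in $Z$. Scale so that $\max(\|u\|,\|u'\|)=1$ and reduce all digits to the residue field. Let $h$ be the least index at which $u$ or $u'$ has a unit digit. Then $h\le M$ by (a). In the relevant coordinate, the digit of index $h$ of $u+u'$ has the same reduction as $\alpha\xi+\beta\xi'$, where $\xi$ and $\xi'$ are the corresponding digits of $x^{(i)}$ and $x^{(i+1)}$. At a Gauss point of either path we have $|\alpha\xi+\beta\xi'|=\max(|\alpha\xi|,|\beta\xi'|)=1$. So $\|u+u'\|=1$ and (a) holds. By \eqref{eq:chain} and the choice of $x^*$ we have $f_j(u+u')=f_j(u)$ in $W_{L_j}$, and so (b) holds as well.
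\end{proof}

\subsection{A rational point}

\begin{proof}[Proof of Proposition~\ref{prop:Witt}]
We may assume that $\Omega$ is not algebraically closed. Let $\Omega_1$ be its extension of degree $\ell$, and let $Z_1$ be the set defined like $Z$ over $\Omega_1$. Then $Z$ is the quotient of $Z_1$ by $\mathrm{Gal}(\Omega_1/\Omega)=\Z/\ell\Z$. Hrushovski and Loeser proved that a semialgebraic subset of the analytification of a quasi-projective variety has a strong deformation retraction onto a finite simplicial complex \cite[Theorem 14.2.1]{HL}. If the action were free, $Z_1\to Z$ would be a covering and we would have $\chi(Z_1)=\ell\chi(Z)$. But both Euler characteristics equal $1$ by Lemma~\ref{lem:acyclic}.

So there is a $w\in Z$ with a single preimage, which means that $\HH(w)\otimes_\Omega\Omega_1$ is a field. By Hensel's lemma the residue field of $\HH(w)$ does not contain that of $\Omega_1$. It is therefore a regular extension of the residue field of $\Omega$. The latter is pseudo-algebraically closed, hence existentially closed in this extension. The value group of $\Omega$ is nontrivial and divisible, hence existentially closed in that of $\HH(w)$. By a theorem of Kuhlmann, a tame field is existentially closed, as a valued field, in any extension with these two properties (see \cite[Theorem 7.1]{Kuhlmann}, and \cite[\S1.1]{GK} for this formulation). Thus $Z$ has an $\Omega$-rational point $x$, and we scale it so that $\|x\|=1$.
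\end{proof}

\begin{cor}\label{cor:admissible}
An admissible field of characteristic $0$ is $C'_{\delta-1}$.
\end{cor}

\begin{proof}
If $\delta=1$, the field is algebraically closed. If $\delta=2$, take forms in $N>\sum d_j$ variables, scaled to have integral coefficients. Two copies of this system in disjoint sets of variables satisfy Proposition~\ref{prop:Witt}\eqref{it:general} with $M=0$ and $L=1$, since $2\sum d_j<2N-1$. By Lemma~\ref{lem:Henselian}\eqref{it:approx} the doubled system has a nontrivial zero, and then so does the original one.
\end{proof}

\section{Residue fields of the Fargues--Fontaine disc}\label{sec:FF}

In this section $K=W(k)[1/p]$. Let $K'$ be its unramified algebraic extension with residue field $k'$. Let $E$ be an algebraic closure of the Laurent series field $k((\varpi))$, and let $C$ be its completion. If $k$ is algebraically closed, put $E_0=E$. If $k$ is finite, lift Frobenius to an automorphism of $E/k((\varpi))$, and let $E_0$ be the fixed field of the pro-$\ell$ part of the closed subgroup it generates. In both cases $E_0$ is perfect, has residue field $k'$, and satisfies $E_0\kbar=E$. Its completion $C_0$ is therefore admissible. We set
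\[
A=W(\calO_C),\qquad A_0=W(\calO_{C_0}).
\]

\begin{lemma}\label{lem:congruence}
Let $f_1,\dots,f_r$ be forms over $A_0$ of degrees $d_j$ in $N>\sum d_j^\delta$ variables. Let $D=\sum d_j$, let $\mu\ge1$ be an integer, and put $M=D\mu$. For every $\eps>0$ there is an $x\in A_0^N$, with a unit digit of index at most $M$, such that the digits of $f_j(x)$ of index less than $d_jM+\mu$ have absolute value at most $\eps$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:Witt} with $L_j=d_jM+\mu$. If $\delta=1$, then $\sum L_j\le(N-1)M+r\mu\le NM$. If $\delta=2$, then $\sum d_jL_j\le(N-1)M+D\mu=NM$. In both cases $NM<N(M+1)-1$.
\end{proof}

\begin{cor}\label{cor:Kprime}
The field $K'$ is $C'_\delta$.
\end{cor}

\begin{proof}
Apply the lemma, with $\eps<1$, to forms over $\calO_{K'}\subset W(k')\subset A_0$. The image $\bar x$ of $x$ under the reduction map $A_0\to W(k')$ satisfies $|\bar x|\ge|p|^M$ and $|f_j(\bar x)|\le|p|^{d_jM+\mu}\le|p|^\mu|\bar x|^{d_j}$. Since $\calO_{K'}$ is dense in $W(k')$, Lemma~\ref{lem:Henselian}\eqref{it:approx} applies.
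\end{proof}

Let $\calY$ be the space of multiplicative seminorms $y$ on $A$ that are bounded by $1$ and satisfy $|p|_y=|p|$ and $0<|[\varpi]|_y<1$, with the topology of pointwise convergence. For $y\in\calY$, the function $a\mapsto|[a]|_y$ is a positive power of the absolute value of $C$, and
\begin{equation}\label{eq:digits}
\Bigl|\sum[x_i]p^i\Bigr|_y\le\sup_i|[x_i]|_y\,|p|^i .
\end{equation}
Let $\HH(y)$ be the completed residue field of $y$, and let $\HH_0(y)$ be the closure of the subfield generated by the image of $A_0$. Define the \defi{radius} of $y$ by
\[
\rho(y)=\inf_{a\in\mm_C}\frac{|p-[a]|_y}{|p|}\in[0,1].
\]
We use two theorems of Fargues and Fontaine \cite[\S\S2.2, 2.4]{FF}.
\begin{enumerate}
\item[(FF1)] If the image of $x\in A$ in $W(\kbar)$ has $p$-adic valuation $e<\infty$, then $x$ is a unit times $\prod_{h=1}^e(p-[a_h])$ for some $a_h\in\mm_C$.
\item[(FF2)] If $0\ne a\in\mm_C$, then $A/(p-[a])$ is the valuation ring of an algebraically closed field, and each of its elements is the image of $[c]$ for some $c\in\calO_C$.
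\end{enumerate}

\subsection{When the radius is positive}
Lemma~\ref{lem:congruence} produces vectors $x$ at which the forms are small. However, $x$ itself may be very small at $y$, because its zeros may cluster near $y$. We get around this by posing the same problem at many Frobenius translates of $y$ at once. The zeros of $x$ cannot cluster near all of them.

\begin{prop}\label{prop:positive}
If $\rho(y)>0$, then $\HH_0(y)$ is $C'_\delta$, and the image of $[\varpi]$ in $\HH_0(y)$ is transcendental over $K$.
\end{prop}

\begin{proof}
If $P\in W(k)[t]$ and $P(0)\ne0$, then (FF1) applies to $P([\varpi])$, and none of its factors vanishes at $y$. This proves the second statement.

For the first, let $f_1,\dots,f_r$ be forms over $\HH_0(y)$ in $N>\sum d_j^\delta$ variables and let $\eps>0$. By Lemma~\ref{lem:Henselian}\eqref{it:approx} it is enough to find $x\in A_0^N$ with $|x|_y\ne0$ and $|f_j(x)|_y\le\eps|x|_y^{d_j}$. Approximating the coefficients, clearing denominators and decreasing $\eps$, we may assume that the $f_j$ are forms over $A_0$.

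Write $\rho=\rho(y)$ and $D=\sum d_j$, and choose an integer $B\ge1$ such that $|p|<\rho^{\,d_jD/B}$ for all $j$. Let $\sigma$ be the Frobenius automorphism of $A$. It restricts to an automorphism of $A_0$. For $1\le i\le B$ put $y_i=y\circ\sigma^{-i}\in\calY$. Then $\rho(y_i)=\rho$ and $|[a]|_{y_i}=|[a]|_y^{1/p^i}$. In particular $|[\varpi]|_{y_i}=|p|^{s_i}$ for distinct positive numbers $s_i$.

There are monomials $e_1,\dots,e_B$ in $p$ and $[\varpi]$ such that
\begin{equation}\label{eq:separate}
|e_h|_{y_i}\le\eps\,|e_i|_{y_i}\qquad(h\ne i).
\end{equation}
Indeed, for fixed $i$ the quantity $s_h^{1/2}+s_h^{-1/2}s_i$ attains its minimum only at $h=i$. So we can take for the exponents of $e_h$ a rational approximation to $(s_h^{1/2},s_h^{-1/2})$, multiplied by a sufficiently large and divisible integer independent of $h$.

Apply Lemma~\ref{lem:congruence} to the forms $g_j=\sum_ie_i\,\sigma^i(f_j)$. In view of \eqref{eq:digits}, for every $\mu$ we obtain an $x\in A_0^N$, with a unit digit of index at most $M=D\mu$, such that
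\[
|g_j(x)|_{y_i}\le|p|^{d_jM+\mu}\qquad\text{for all $i$ and $j$}.
\]
By (FF1), some coordinate of $x$ is a unit times a product of at most $M$ factors $p-[a_h]$. At $y_i$ each factor has absolute value at least $\rho|p|$. It has absolute value at least $|p|$ unless $|[a_h]|_{y_i}=|p|$, and for a given $h$ this equality holds for at most one $i$. Hence there is an $i$ for which it holds for at most $M/B$ values of $h$. For this $i$ we have $|x|_{y_i}\ge|p|^M\rho^{M/B}$, and so
\[
|g_j(x)|_{y_i}\le\bigl(|p|\,\rho^{-d_jD/B}\bigr)^\mu\,|x|_{y_i}^{d_j}.
\]
The monomials $e_i$ do not depend on $\mu$. So if $\mu$ is large, the right side is at most $\eps|e_i|_{y_i}|x|_{y_i}^{d_j}$. Together with \eqref{eq:separate} this gives $|\sigma^i(f_j)(x)|_{y_i}\le\eps|x|_{y_i}^{d_j}$. The vector $\sigma^{-i}(x)$ is then the one we want.
\end{proof}

\subsection{When the radius is zero}

\begin{prop}\label{prop:zero}
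If $\rho(y)=0$, then $\HH_0(y)$ is admissible. Consequently, the rational function field $\HH_0(y)(t)$ is $C'_\delta$.
\end{prop}

\begin{proof}
There are nonzero $a\in\mm_C$ with $|p-[a]|_y$ arbitrarily small. By (FF2), every element of $A$ is therefore arbitrarily close at $y$ to a Teichm\"uller representative. Taking quotients, we see that the images of the $[c]$, for $c\in\calO_C$, are dense in the valuation ring of $\HH(y)$. So the residue field of $\HH(y)$ is $\kbar$. By (FF2) again, every nonconstant monic polynomial over that valuation ring takes arbitrarily small values. As $\HH(y)$ is complete, it is algebraically closed.

The subring of $A$ generated by $A_0$ and $\calO_{K^\nr}$ contains $p$ and $[\varpi]$ and surjects onto $\calO_C/\varpi$, because $E_0\kbar=E$. It is thus dense in $A$ for the $(p,[\varpi])$-adic topology. So the Henselian field $\HH_0(y)K^\nr$ is dense in $\HH(y)$, and it is algebraically closed by Krasner's lemma. Hence all finite extensions of $\HH_0(y)$ are unramified. Its residue field lies between $k'$ and $\kbar$, so it is admissible. The last statement follows from Corollary~\ref{cor:admissible} and Lemma~\ref{lem:TsenLang}.
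\end{proof}

\subsection{Approximation by polynomial covers}

\begin{lemma}\label{lem:polynomial}
Let $a_1,\dots,a_s\in A_0$ and $b\ge1$. There are a finite extension $K_1\subset K'$ of $K$, an element $\tau\in\calO_{C_0}$, and polynomials $h,h_1,\dots,h_s\in\calO_{K_1}[T]$ with the following properties.
\begin{enumerate}
\item We have $h=T^ew(T)$, where $w(0)$ is a unit and $|\varpi|=|\tau|^e$.
\item Modulo $(p^b,[\varpi]^b)$ we have $h([\tau])\equiv[\varpi]$ and $h_i([\tau])\equiv a_i$.
\item\label{it:onto} Every point of $(\A^1_{K_1})^\an$ with $0<|T|<1$ is induced by some $y\in\calY$ through $T\mapsto[\tau]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Modulo $(p^b,[\varpi]^b)$, each $a_i$ is a polynomial in $p$, $[\varpi]$ and the Teichm\"uller representatives of finitely many elements of $\calO_{E_0}$. These elements lie in a finite extension $k_1((\tau))\subset E_0$ of $k((\varpi))$, with $k_1\subset k'$. Put $K_1=W(k_1)[1/p]$ and write $\varpi=\tau^eu$ with $u$ a unit. Let $R$ be the perfection of $k_1[[\tau]]$. The polynomials over $\calO_{K_1}$ in the $p$-power roots of $[\tau]$ surject onto $R/\tau$, so they are $(p,[\tau])$-adically dense in $W(R)$. After replacing $\tau$ by a $p$-power root and changing $e$ accordingly, we can therefore approximate the $a_i$ and $[u]$ by polynomials $h_i$ and $w$ in $[\tau]$. This gives the first two properties.

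For \eqref{it:onto}, let $H$ be a completed algebraic closure of the completed residue field of the given point. A compatible system of $p$-power roots of $T$ defines an element $T^\flat$ of the tilt $H^\flat$. The continuous embedding $k_1((\tau))\to H^\flat$ with $\tau\mapsto T^\flat$ extends to $C$. Composing $A\to W(\calO_{H^\flat})$ with Fontaine's map $W(\calO_{H^\flat})\to\calO_H$ gives an $\calO_{K_1}$-algebra homomorphism that sends $[\tau]$ to $T$. This defines $y$.
\end{proof}

\begin{lemma}\label{lem:open}
Let $\theta\colon S\to\A^1_K$ be a smooth morphism and let $y\in\calY$. Suppose that $[\varpi]\in\theta(S(\HH_0(y)))$. Then there are a tuple $a=([\varpi],a_1,\dots,a_s)$ in $A_0$ and finitely many polynomials $P_j,Q_j$ over $W(k)$ such that
\begin{enumerate}
\item $|P_j(a)|_y<|Q_j(a)|_y$ for all $j$, and
\item if $H/K$ is complete and $a'\in H^{s+1}$ satisfies $|P_j(a')|<|Q_j(a')|$ for all $j$, then the first coordinate of $a'$ lies in $\theta(S(H))$.
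\end{enumerate}
\end{lemma}

\begin{proof}
Zariski locally around the given point, $S$ is defined by $G(t,v,\zeta)=0$ and $g(t,v,\zeta)\ne0$. Here $G$ and $g$ are polynomials, $v$ is a tuple of variables, $\zeta$ is a single variable, and $\partial G/\partial\zeta$ does not vanish at the point. Let $G_i$ and $g_i$ be the $i$th Hasse derivatives with respect to $\zeta$. Consider the inequalities
\[
0<|G_1|,\qquad 0<|g|,\qquad |G^{i-1}G_i|<|G_1^i|\quad(i\ge2),\qquad |G^ig_i|<|G_1^ig|\quad(i\ge1).
\]
If they hold at a point over a complete field, then Hensel's lemma allows us to change $\zeta$ by an element of absolute value $|G/G_1|$ so that $G=0$ and $g\ne0$. They hold at the given point, where $G=0$. So they hold at a nearby point with $t=[\varpi]$ whose other coordinates are quotients of elements of $A_0$. It remains to clear denominators, and to add inequalities stating that the denominators are nonzero.
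\end{proof}

We can now make $V$ soluble on a whole annulus.

\begin{prop}\label{prop:cover}
Let $V$ satisfy the hypothesis of Theorem~\ref{thm:universal}, and let $0<r_0\le r_1<1$. There are a finite extension $K_1\subset K'$ of $K$ and a polynomial $h=T^ew(T)\in\calO_{K_1}[T]$, with $e\ge1$ and $w(0)$ a unit, such that the pullback of $V$ to $K_1(T)$ along $t=h(T)$ is soluble at every point with $r_0\le|T|^e\le r_1$.
\end{prop}

\begin{proof}
Let $y\in\calY$. We claim that there are an integral variety $S$ and a smooth morphism $\theta\colon S\to\A^1_K$ such that $[\varpi]\in\theta(S(\HH_0(y)))$ and $V$ has a point over the extension $K(S)$ of $K(t)$.

If $\rho(y)>0$, then by Proposition~\ref{prop:positive} the rule $t\mapsto[\varpi]$ embeds $K(t)$ in the $C'_\delta$ field $\HH_0(y)$. So $V$ has a point over a finitely generated subextension. We take for $S$ a model of this subextension, shrunk so that $t$ defines a smooth morphism. If $\rho(y)=0$, then by Proposition~\ref{prop:zero} the scheme $V$ has a point over $K(S_0)(t)$, for some smooth integral variety $S_0$ with $K(S_0)\subset\HH_0(y)$. We take $S=S_0\times\A^1$. This proves the claim.

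Lemma~\ref{lem:open} now gives inequalities $|P_j(a)|<|Q_j(a)|$. They hold on a neighborhood of $y$ on which the $|Q_j(a)|$ are bounded below by a positive constant. The set of $y\in\calY$ with $r_0\le|[\varpi]|_y\le r_1$ is closed in $[0,1]^A$, hence compact. Cover it by finitely many of these neighborhoods, and choose $b$ such that $\max(|p|,r_1)^b$ is smaller than all the lower bounds. On this compact set the inequalities then persist when the tuples $a$ are changed modulo $(p^b,[\varpi]^b)$. Apply Lemma~\ref{lem:polynomial} to the entries of all the tuples.

Let $F=K_1(T)$ and let $z$ be a point with $r_0\le|T|^e\le r_1$. It is induced by a point of the compact set above. So for one of our varieties $S$ we have $h(T)\in\theta(S(\HH(z)))$. It follows that $h(T)\in\theta(S(F_z))$; if $z$ is a closed point, this uses the smoothness of $\theta$. Thus the smooth generic fiber $S_\eta$ of $\theta$ has an $F_z$-point. Since $F_z$ is complete, the $F_z$-points are Zariski dense in a component of $(S_\eta)_{F_z}$. One of them lies in the domain of the rational map from $S_\eta$ to $V$, and so $V(F_z)\ne\emptyset$.
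\end{proof}

\section{The Proof of Theorem~\ref{thm:Main}}\label{sec:proof}

We will use that norm groups are compatible with extension of scalars and with norms in finite extensions. We also need a remark on Weil restriction. Let $F_1/F_0$ be a finite separable extension, let $V_1$ be quasi-projective over $F_1$, and let $V_0$ be its Weil restriction to $F_0$. A point of $V_0$ over $L$ is a point of $V_1$ over each factor of $L\otimes_{F_0}F_1$. Hence
\begin{equation}\label{eq:Weil}
N_1(V_0/F_0)\subset N_1(V_1/F_1).
\end{equation}
Moreover, if $V_1$ has a point over every $C'_\delta$ extension of $F_1$, then by Lemma~\ref{lem:TsenLang} the scheme $V_0$ has a point over every $C'_\delta$ extension of $F_0$.

\begin{lemma}\label{lem:units}
Let $K=W(k)[1/p]$ and let $V$ satisfy the hypothesis of Theorem~\ref{thm:universal}. Then $\calO_K^\times\subset N_1(V/K(t))$.
\end{lemma}

\begin{proof}
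If $\delta=1$, then $\overline K(t)$ is $C_1'$, so $V$ has a point over $L(t)$ for some finite $L/K$. The norm $L^\times\to K^\times$ is surjective because $k$ is algebraically closed \cite[Chapter X, \S7]{Serre}. If $\delta=2$, then $K^\nr$ is $C'_1$, by Corollary~\ref{cor:Kprime} for its completion and Lemma~\ref{lem:Henselian}\eqref{it:approx}. So $V$ has a point over $L(t)$ for some finite unramified $L/K$, and every unit is a norm from $L$ \cite[Chapter V, \S2]{Serre}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
We may replace $V$ by the disjoint union of the members of a finite affine open cover. We first reduce to the case $K=W(k)[1/p]$. An expression of $t$ as a product of norms over $\widehat K(t)$ consists of finitely many monic separable polynomials, together with units of the algebras they define and points of $V$ over those algebras. These data spread out over a finitely generated $K$-subalgebra of $\widehat K$. Since $K$ is existentially closed in $\widehat K$, they specialize to data of the same kind over $K(t)$. So we may assume that $K$ is complete. It is then finite over $W(k)[1/p]$, and \eqref{eq:Weil} completes the reduction.

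It suffices to show, for each prime $\ell$, that $N_1(V/K(t))$ contains a power of $t$ with exponent prime to $\ell$. Fix $\ell$ and use the notation of Section~\ref{sec:FF}. Let $\nu$ be the degree of a closed point of $V$.

By Corollary~\ref{cor:Kprime} and Lemma~\ref{lem:Henselian}\eqref{it:Puiseux}, $V$ has a point over $K'((t^{1/b}))$ for some $b$. It then has one over the Henselization of $K'(t^{1/b})$, and so over $K_1((t^{1/b}))$ for a finite subextension $K_1$ of $K'/K$. The same holds with $t^{-1}$ in place of $t$, and we may take the same $b$ and $K_1$ for both. The norm of $t^{1/b}$ from $K_1(t^{1/b})$ to $K(t)$ is $\pm t^{[K_1:K]}$. The degree $[K_1:K]$ is prime to $\ell$, and the sign is harmless by Lemma~\ref{lem:units}. We may therefore replace $K$ by $K_1$ and $t$ by $t^{1/b}$, and assume that $V$ is soluble at $0$ and $\infty$.

By Proposition~\ref{prop:LG}, there are $0<r_0\le r_1$ such that $V$ is soluble at all points with $|t|\le r_0$ or $|t|\ge r_1$. Multiplying $t$ by a power of $p^\nu$, we may assume that $r_1$ is less than the radius of convergence of the binomial series $(1+x)^{1/\nu}$, and less than $1$. Let $K_1$ and $h=T^ew(T)$ now be given by Proposition~\ref{prop:cover}. On the open unit disc we have $|h(T)|=|T|^e$. So the pullback $V_h$ of $V$ to $K_1(T)$ is soluble at every point with $|T|<1$.

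The closed sets $\{|T|^e\le r_1\}$ and $\{|T|\ge1\}$ are disjoint. By Lemma~\ref{lem:soft} there is a $u\in K_1(T)^\times$ whose class in $\calQ$ is that of $T$ on the first set and is trivial on the second. Proposition~\ref{prop:LG} gives $u\in N_1(V_h/K_1(T))$. Hence
\[
a:=N_{K_1(T)/K_1(t)}(u)\in N_1(V/K_1(t)).
\]
Let us compute the class of $a$ on the disc $|t|\le r_1$. A point above this disc lies in one of the two closed sets, and those in the second contribute $\nu$th powers. So the class of $a$ is that of the norm of $T$ for the finite map that $h$ induces from the open unit disc to itself. By Weierstrass preparation we have $h(T)-t=U(t,T)P(t,T)$, where $U$ is a unit of $\calO_{K_1}[[t,T]]$ and $P$ is a distinguished polynomial of degree $e$ in $T$. The norm in question is
\[
(-1)^eP(t,0)=(-1)^{e+1}\,t/U(t,0)\ \in\ c\,t\,\bigl(1+t\,\calO_{K_1}[[t]]\bigr),\qquad c\in\calO_{K_1}^\times .
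\]
By the choice of $r_1$, the last factor is a $\nu$th power near the disc $|t|\le r_1$. The class of $a/ct$ is thus supported outside this disc, where $V$ is soluble. A second application of Proposition~\ref{prop:LG} gives $a/ct\in N_1(V/K_1(t))$. With Lemma~\ref{lem:units} we conclude that $t\in N_1(V/K_1(t))$, and so $t^{[K_1:K]}\in N_1(V/K(t))$. The exponent is prime to $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Since $m\ge1$, the group $F^\times$ is generated by elements transcendental over $K$. Let $t$ be such an element, and let $F_1$ be the algebraic closure of $K(t)$ in $F$. Then $F_1/K(t)$ is finite and $F/F_1$ is regular of transcendence degree $m-1$. Lemma~\ref{lem:TsenLang}, with $i=\delta$ and $s=m-1$, gives a projective scheme $V_1$ over $F_1$ that has a point over every $C'_\delta$ extension. If $L/F_1$ is finite and $V_1(L)\ne\emptyset$, then $X$ has a point over the field $F\otimes_{F_1}L$. So $N_1(V_1/F_1)\subset N_1(X/F)$. Theorem~\ref{thm:universal} applies to the Weil restriction of $V_1$ to $K(t)$, and \eqref{eq:Weil} gives $t\in N_1(X/F)$.
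\end{proof}

\begin{lemma}\label{lem:residue}
Let $X$ be a nonempty projective scheme over a field $F$ of characteristic $0$. If $t\in N_1(X/F(t))$, then $X$ has index $1$ over $F$.
\end{lemma}

\begin{proof}
Let $L/F(t)$ be finite with $X(L)\ne\emptyset$. The order at $t=0$ of a norm from $L$ is an integral combination of the residue degrees of the places of $L$ above $t=0$. By properness, $X$ has a point over the residue field of each such place. So the index of $X$ divides the order at $t=0$ of every element of $N_1(X/F(t))$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:index}]
Apply Theorem~\ref{thm:Main} over $F(t)$, and then Lemma~\ref{lem:residue}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:Qpnr} and~\ref{cor:Qp}]
The property $C_i^q$ implies $C_{i+1}^q$. By the norm residue isomorphism theorem, a field of characteristic $0$ is $C_0^q$ if and only if its cohomological dimension is at most $q$ (see \cite[\S4]{Wittenberg}). Theorem~\ref{thm:Main} and Corollary~\ref{cor:index} give $C_\delta^1$ and $C_{\delta+1}^0$. For $\delta=1$ this covers all pairs with $i+q\ge2$. The field is not $C_0^1$, since it has cohomological dimension $2$. It is not $C_1^0$ either: some finite extension carries a noncommutative central division algebra, and its reduced norm defines a hypersurface with $d\le n$ and index greater than $1$. For $\delta=2$ the only remaining case of Corollary~\ref{cor:Qp} is $q=2$. It is proved in \cite{ILA} that $N_2(X/F)=K_2(F)$ when $d\le n$ and the curve has a point over $K^\nr$.
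\end{proof}

\subsection{Necessity of the hypotheses}\label{sec:hypotheses}
The usual normic forms show that \eqref{eq:Main} is sharp, and that Theorem~\ref{thm:Main} applies to hypersurfaces of index greater than $1$.

\begin{example}
Let $d$ be a prime and let $\pi$ be a uniformizer of $K$. If $\delta=1$, let $g(x)=x^d$. If $\delta=2$, let $g$ be the norm form of the unramified extension of degree $d$. For $s\ge0$, let $X_s$ be the hypersurface over $F_s=K(t_1,\dots,t_s)$ defined by the form
\[
\sum_{0\le a_0,\dots,a_s<d}\pi^{a_0}t_1^{a_1}\cdots t_s^{a_s}\,g(x_{a_0,\dots,a_s})
\]
in $d^{s+\delta}$ variables. Let $m\ge1$.
\begin{enumerate}
\item The hypersurface $X_m$ has index $d$, although $N_1(X_m/F_m)=F_m^\times$.
\item The hypersurface $X_{m-1}$ lies in $\PP^n$ with $n=d^{m+\delta-1}-1$, and $t_m\notin N_1(X_{m-1}/F_m)$.
\end{enumerate}
\end{example}

\begin{proof}
The field $F_s$ has a valuation with residue field $k$ whose value group is free on the values of $\pi,t_1,\dots,t_s$. Let $L/F_s$ have degree prime to $d$. Some extension of this valuation to $L$ has local degree prime to $d$, and its ramification index and residue degree are then prime to $d$. For this extension, the value of $g$ at a nonzero vector is nonzero and has valuation divisible by $d$. The monomials $\pi^{a_0}t_1^{a_1}\cdots t_s^{a_s}$ have distinct valuations modulo $d$. So $X_s(L)=\emptyset$, and $X_s$ has index $d$. The first statement now follows from Theorem~\ref{thm:Main}, and the second from Lemma~\ref{lem:residue}.
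\end{proof}

\begin{thebibliography}{HHK09}

\bibitem[Ber90]{Ber90} V.~G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem[Ber93]{Ber93} V.~G. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).

\bibitem[BS83]{BS} S.~Bloch and V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).

\bibitem[BF19]{BF} M.~Brown and T.~Foster, \emph{Rational connectivity and analytic contractibility}, J. Reine Angew. Math. 747 (2019).

\bibitem[CTM04]{CTM} J.-L. Colliot-Th\'el\`ene and D.~Madore, \emph{Surfaces de del Pezzo sans point rationnel sur un corps de dimension cohomologique un}, J. Inst. Math. Jussieu 3 (2004).

\bibitem[CV23]{CV} B.~Creutz and B.~Viray, \emph{Degrees of points on varieties over Henselian fields}, arXiv preprint, 2023.

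\bibitem[FF18]{FF} L.~Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).

\bibitem[FM86]{FM} J.~Fresnel and M.~Matignon, \emph{Sur les espaces analytiques quasi-compacts de dimension $1$ sur un corps valu\'e complet ultram\'etrique}, Ann. Mat. Pura Appl. 145 (1986).

\bibitem[Gam25]{Gambardella} F.~Gambardella, \emph{Kato--Kuzumaki's properties for function fields over higher local fields}, arXiv:2504.13100.

\bibitem[GK26]{GK} F.~Gambardella and K.~Kartas, \emph{Transfer principles and the Kato--Kuzumaki conjecture}, arXiv:2603.01815.

\bibitem[HHK09]{HHK} D.~Harbater, J.~Hartmann and D.~Krashen, \emph{Applications of patching to quadratic forms and central simple algebras}, Invent. Math. 178 (2009).

\bibitem[HL16]{HL} E.~Hrushovski and F.~Loeser, \emph{Non-archimedean tame topology and stably dominated types}, Ann. of Math. Stud. 192, Princeton Univ. Press, 2016.

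\bibitem[Izq18]{Izquierdo} D.~Izquierdo, \emph{On a conjecture of Kato and Kuzumaki}, Algebra Number Theory 12 (2018), 429--454.

\bibitem[ILA24]{ILA} D.~Izquierdo and G.~Lucchini Arteche, \emph{On Kato and Kuzumaki's properties for the Milnor $K_2$ of function fields of $p$-adic curves}, Algebra Number Theory 18 (2024), 815--846.

\bibitem[KK86]{KK} K.~Kato and T.~Kuzumaki, \emph{The dimension of fields and algebraic $K$-theory}, J. Number Theory 24 (1986), 229--244.

\bibitem[Kuh16]{Kuhlmann} F.-V. Kuhlmann, \emph{The algebra and model theory of tame valued fields}, J. Reine Angew. Math. 719 (2016), 1--43.

\bibitem[Lan52]{Lang} S.~Lang, \emph{On quasi algebraic closure}, Ann. of Math. 55 (1952).

\bibitem[Lee13]{Leep} D.~B. Leep, \emph{The $u$-invariant of $p$-adic function fields}, J. Reine Angew. Math. 679 (2013).

\bibitem[Meh19]{Mehmeti} V.~Mehmeti, \emph{Patching over Berkovich curves and quadratic forms}, Compos. Math. 155 (2019).

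\bibitem[Mer91]{Merkurjev} A.~S. Merkurjev, \emph{Simple algebras and quadratic forms}, Izv. Akad. Nauk SSSR Ser. Mat. 55 (1991).

\bibitem[MB12]{MB} L.~Moret-Bailly, \emph{An extension of Greenberg's theorem to general valuation rings}, Manuscripta Math. 139 (2012).

\bibitem[Ser79]{Serre} J.-P. Serre, \emph{Local fields}, Grad. Texts in Math. 67, Springer, 1979.

\bibitem[Wit15]{Wittenberg} O.~Wittenberg, \emph{Sur une conjecture de Kato et Kuzumaki concernant les hypersurfaces de Fano}, Duke Math. J. 164 (2015).

\end{thebibliography}

\end{document}
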